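\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\hg}{h_{\gcd}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoBCZ}{Theorem (Bugeaud, Corvaja and Zannier, 2003)}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{Greatest common divisors on Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G09 (11G50, 11J61, 11J93)}
\keywords{Drinfeld module, greatest common divisor, height, Hasse
derivative, auxiliary polynomial}

\begin{document}

\begin{abstract}
We prove the analogue of the theorem of Bugeaud, Corvaja and Zannier
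for Drinfeld modules of generic characteristic and arbitrary rank: if
$x$ and $y$ are independent, the degree of
$\gcd(\phi_a(x),\phi_a(y))$ is negligible compared with the height.
More generally, we bound the common divisor of the values of two
coprime polynomials on any finitely generated submodule of a power of
the Drinfeld module. The subspace theorem, which fails in positive
characteristic, is replaced by a result of algebraic independence for
points of large height.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this text is to bound greatest common divisors along
finitely generated submodules of a Drinfeld module. We first recall
what is known for the multiplicative group, then state our results,
and finally describe the tools used to prove them.

Throughout, $K_0$ is a function field in one variable with constant
field $\FF_q$ of characteristic $p$, and $A$ is the ring of elements
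of $K_0$ regular away from a fixed place. We are given a finite
extension $K$ of $K_0$ and a Drinfeld $A$-module $\phi$ over $K$ of
rank $r\ge1$. Its characteristic is \emph{generic}: the linear
coefficient of the additive polynomial $\phi_a$ is $a$. We write $E$
for the ring of endomorphisms of $\phi$ over $\overline K$.

The model for all statements of the kind we consider is the following
result \cite{BCZ}.

\begin{theoBCZ}
If $x,y\ge2$ are multiplicatively independent integers and
$\varepsilon>0$, then $\log\gcd(x^n-1,y^n-1)\le\varepsilon n$ for all
sufficiently large $n$.
\end{theoBCZ}

Corvaja and Zannier \cite{CZ05} in dimension $2$, then Levin
\cite{Le} in any dimension, extended it to pairs of coprime
polynomials evaluated on a finitely generated subgroup of a torus.
Silverman \cite{Si05} recognised these inequalities as cases of
Vojta's conjecture for blow-ups. Assuming that conjecture, he treated
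elliptic curves, and Huang \cite{Hu} treated orbits of polynomials.
Over function fields of characteristic zero the common divisor is
even bounded, by a theorem of Ailon and Rudnick \cite{AR}. In
characteristic $p$ the literal analogue is false because of the
Frobenius map \cite{Si04}; see \cite{CZ13} for what survives.

In the arithmetic of $\FF_q[T]$, however, the counterpart of $x^n-1$
is the value $\phi_a(x)$ of a Drinfeld module, and common divisors of
such values were considered by Denis \cite{De11}. The proofs for tori
over number fields do not carry over. They rest on the subspace
theorem, and Mahler \cite{Ma} showed that Roth's inequality already
fails in characteristic $p$. To our knowledge, the following
statement was open even for the Carlitz module.

\begin{theo}\label{bcz}
Suppose that $A=\FF_q[T]$ and that $\phi_T$ has coefficients in $A$.
Let $x,y\in A$ be linearly independent over $E$ and let
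$\varepsilon>0$. Then
\[
\deg\gcd(\phi_a(x),\phi_a(y))\le\varepsilon\,q^{r\deg a}
\]
for all but finitely many $a\in A$.
\end{theo}

The degrees of $\phi_a(x)$ and $\phi_a(y)$ have order $q^{r\deg a}$.
Some independence is needed, since $\phi_a(x)$ divides $\phi_a(y)$
when $y=\phi_b(x)$. So is some hypothesis on the characteristic: for
$\phi_T(X)=X^q$, $x=T$, $y=T^{q+1}$ and $a=T^n$, the common divisor
is $T^{q^n}$.

We deduce Theorem~\ref{bcz} from the analogue of Levin's theorem. For
a place $v$ of $K$, of degree $\deg v$ over $\FF_q$, put
$\log|y|_v=-\deg v\cdot\ord_v(y)/[K:K_0]$. For $P\in K^g$ and
$y,y'\in K^\times$ let
\[
h(P)=\sum_v\log^+\max_i|P_i|_v,\qquad
\hg(y,y')=\sum_v\log^+\frac1{\max(|y|_v,|y'|_v)}.
\]
Neither quantity changes when $K$ is enlarged. For $e\in E^g$ we
write $e\cdot P=e_1(P_1)+\dots+e_g(P_g)$. A \emph{special
hypersurface} of $\mathbf G_a^g$ is one with an equation $e\cdot X=c$,
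where $e\ne0$ and $c\in\overline K$. The ring $A$ acts diagonally on
$K^g$ through $\phi$.

\begin{theo}\label{main}
Let $\Gamma$ be a finitely generated $A$-submodule of $K^g$, let
$F,G\in K[X_1,\dots,X_g]$ be nonzero and coprime, and let
$\varepsilon>0$. Outside a finite union of special hypersurfaces,
every $P\in\Gamma$ satisfies
\[
F(P)G(P)\ne0\qquad\text{and}\qquad\hg(F(P),G(P))\le\varepsilon h(P).
\]
\end{theo}

There is no condition on the rank of $\phi$ or of $\Gamma$, on the
reduction of $\phi$ or on its endomorphisms, and all places are
counted in $\hg$. On the other hand, the proof is ineffective, and we
treat only powers of a single Drinfeld module. The nonvanishing
assertion, which we need along the way, is of the Mordell--Lang type
proposed by Denis \cite{De92}; for earlier results in that direction
see \cite{Gh,GT08}.

As an application we obtain the counterpart of a theorem of Corvaja,
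Rudnick and Zannier \cite{CRZ} on orders modulo an integer.

\begin{coro}\label{order}
In the setting of Theorem~\ref{bcz} and for $N\in A\setminus\{0\}$,
let $a_N$ generate the annihilator of $(x,y)$ modulo $N$. Then
$q^{r\deg a_N}/\deg N$ tends to infinity with $\deg N$.
\end{coro}

Let us describe the ingredients of the proof and their origin. As in
the method of Vojta \cite{Vj} and Faltings \cite{Fa}, we take many
points of $\Gamma$ which have very different heights and are almost
proportional. A polynomial of degree $L$ adapted to this
proportionality takes at $m$ such points a value of normalised height
$O(L)$, whatever $m$ is. We ask that it vanish as soon as \emph{one}
of its $m$ arguments lies on $F=G=0$. Since this locus has
codimension $2$, a degree $L$ of order $\sqrt m$ is enough. The value
is then divisible by the product of $m$ common divisors, and this is
too much if they are all large.

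The difficulty is to show that the value is not zero, because Roth's
lemma and Faltings's product theorem fail in characteristic $p$. We
bring the points to the same height by powers of the Frobenius map
and prove that they then become algebraically independent over the
elements of small height. For this we use derivations of $K$, a tool
going back to Osgood \cite{Os} and Voloch \cite{Vo} in Diophantine
approximation in positive characteristic. We also use the
$\infty$-adic representation of Drinfeld and J.-K.~Yu \cite{Yu}, whose
image was determined by Zywina \cite{Zy}; this is the only deep result
that we quote. Error terms are absorbed by working in an ultrapower,
in the manner of Robinson and Roquette \cite{RR}.

\section{Preliminaries}\label{prelim}

In this section we fix a finitely generated submodule $\Gamma$ of
$K^g$. We allow ourselves to enlarge $K$ and to conjugate $\phi$ by a
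homothety; this is justified in \S\ref{reductions}.

\subsection{Endomorphisms}
We write $\tau$ for the $p$-th power map. The additive polynomials
over a field $\Omega$ form the ring $\Omega\{\tau\}$, whose left
ideals are principal.

\begin{lemma}\label{commutant}
Let $a\in A$ be nonconstant and let $\Omega$ be a field containing
$\overline K$. The commutant of $\phi_a$ in $\Omega\{\tau\}$ is $E$,
and $E$ is a commutative domain.
\end{lemma}

\begin{proof}
If $c\tau^i$ is the lowest term of a nonzero element of the
commutant, then $a^{p^i}=a$, so $i=0$. Taking the linear coefficient
therefore embeds the commutant in $\Omega$. In particular it is
commutative, and its elements commute with $\phi(A)$. They preserve
the kernels of the $\phi_{a^n}$, whose union is an infinite subset of
$\overline K$, so their coefficients lie in $\overline K$.
\end{proof}

The $A$-module $E$ is finitely generated \cite[\S4.7]{Go}, and we
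assume that $E\subset K\{\tau\}$.

\subsection{Conjugation at infinity}
Choose a nonconstant $\theta\in A$ and put $f=\phi_\theta$. After a
conjugation, $f$ is monic:
\[
f=a_0+a_1\tau+\dots+a_R\tau^R,\qquad a_0=\theta,\quad a_R=1,\quad
d:=\deg f=p^R.
\]
There is an $\FF_q$-linear series
$u=1+u_1\tau^{-1}+u_2\tau^{-2}+\cdots$ in the skew field
$\overline K((\tau^{-1}))$ such that
\begin{equation}\label{conj}
fu=u\tau^R.
\end{equation}
Indeed this prescribes $u_i^d-u_i$ as a polynomial in the preceding
coefficients. In particular the $u_i$ are separable over $K$. The
series $u^{-1}\phi_au$ commute with $\tau^R$, so their coefficients
lie in $\FF_d$.

Let $W_K$ be the group of those
$\sigma\in\mathrm{Gal}(K^{\mathrm{sep}}/K)$ which act on
$\overline{\FF}_p$ as an integral power $\tau^{\deg\sigma}$. The
$\infty$-adic representation of $\phi$ is defined on $W_K$ by
$\rho_\infty(\sigma)=\sigma(u)\tau^{\deg\sigma}u^{-1}$.

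\begin{theo}[Zywina {\cite[\S1]{Zy}}]
For a Drinfeld module of generic characteristic over a finitely
generated field, the image of $\rho_\infty$ is commensurable with the
multiplicative group of the centraliser of $E$ in
$\overline K((\tau^{-1}))$.
\end{theo}

As $f$ lies in this centraliser, we have $\rho_\infty(\sigma)=f^n$
for some $\sigma$ and some $n\ge1$. By \eqref{conj} this means that
$\deg\sigma=Rn$ and $\sigma(u)=u$. We replace $\theta$ by $\theta^n$,
which does not change $u$. From now on, therefore,
\begin{equation}\label{constants}
\text{the constant field of $K(u_1,u_2,\dots)$ is contained in
$\FF_d$.}
\end{equation}

\subsection{Derivations and sizes}
Fix a separating element $z$ of $K$ and let $\partial_j$ ($j\ge0$) be
the Hasse derivatives with respect to $z$. They extend to separable
extensions of $K$, they satisfy
$\partial_i\partial_j=\binom{i+j}i\partial_{i+j}$, and
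\[
\Delta y=\sum_{j\ge0}(\partial_jy)s^j
\]
defines a ring homomorphism $K\to K[[s]]$. We have $\Delta y=y$ only
if $y$ is algebraic over $\FF_p$. Expressing the $\partial_j$ through
the Hasse derivatives with respect to a uniformiser, one obtains at
each place $v$ constants $c_{j,v}$ with
\begin{equation}\label{continuity}
|\partial_jy|_v\le c_{j,v}|y|_v\qquad(y\in K).
\end{equation}
The same holds in each finite separable extension.

Since $A$ is finite over $\FF_p[\theta]$, the module $\Gamma$ is
finitely generated over $\FF_p[f]$. We can thus choose a finite
nonempty set $S$ of places such that the ring $O_S$ of $S$-integers
contains $z$, the $a_i$ and the coordinates of all points of $\Gamma$.
We include in $S$ the zeros of $\mathrm dz$, so that $O_S$ is stable
under the $\partial_j$. The \emph{size} $\ell(y)$ of
$y\in\overline K$ is the maximum of $\log^+|y|_v$ over all extensions
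to $\overline K$ of the absolute values $|\cdot|_v$, $v\in S$. The
size of a vector is the largest size of a coordinate. Sizes are
ultrametric, and $\ell\le h\le|S|\ell$ on $O_S^g$.

\begin{lemma}\label{components}
There is a constant $c$ with the following property. If $D$ is a
power of $p$, every $y\in O_S$ is uniquely of the form
$\sum_{0\le l<D}z^ly_l^D$ with $y_l\in K$. Moreover $y_l\in O_S$ and
$\ell(y_l)\le\ell(y)/D+c$.
\end{lemma}

\begin{proof}
The $z^l$ with $0\le l<D$ form a basis of $K$ over its subfield of
$D$-th powers. For $D=p$ we have $y_l^p=\partial_{p-1}(z^{p-1-l}y)$,
whence $y_l\in O_S$ and $\ell(y_l)\le(\ell(y)+c)/p$ by
\eqref{continuity}. The general case follows by iteration.
\end{proof}

\subsection{Descent}
Choose representatives for the finite group $\Gamma/f(\Gamma)$, and a
real number $B$ larger than their sizes and than those of the $a_i$.
As $f$ is monic,
\begin{equation}\label{growth}
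\max(\ell(f(y)),dB)=d\max(\ell(y),B)\qquad(y\in\overline K{}^g),
\end{equation}
and the coefficients of $f^n$ have size at most $d^nB$. For
$P\in\Gamma$ with $\ell(P)>B$ we define the integer $n(P)\ge0$ by
$d^{n(P)}B<\ell(P)\le d^{n(P)+1}B$. The ratio $h(P)/d^{n(P)}$ lies
between two positive constants.

\begin{lemma}\label{descent}
For $0\le i\le n=n(P)$ there is $P^{[i]}\in\Gamma$ with
\[
\ell(P^{[i]})\le d^{n-i+1}B,\qquad\ell(P-f^i(P^{[i]}))\le d^iB.
\]
\end{lemma}

\begin{proof}
Put $P^{[0]}=P$ and choose $P^{[i+1]}$ so that $P^{[i]}-f(P^{[i+1]})$
is one of the representatives. Both bounds follow from
\eqref{growth}.
\end{proof}

Note that for fixed $j$ the points $P^{[n(P)-j]}$ have bounded height,
so they range over a finite set.

\subsection{Small elements and constants}\label{ultra}
Fix a nonprincipal ultrafilter on $\mathbf N$ and let $\KK$ be the
corresponding ultrapower of $K$. It is the field of sequences
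$y=(y_\nu)$ in $K$, two sequences being identified when they agree on
a set of the ultrafilter. Limits and symbols $o(\cdot)$ involving
elements of $\KK$ are taken along the ultrafilter, and we often omit
the index $\nu$. The $\partial_j$ act termwise. The field of
\emph{constants} is
\[
C=\{y\in\KK\,;\ \partial_jy=0\text{ for all }j\ge1\}.
\]
It contains $(y_\nu^{D_\nu})$ whenever the $D_\nu$ are powers of $p$
tending to infinity.

\begin{lemma}\label{wronskian}
Let $y_1,\dots,y_N\in\KK$. The space of $\lambda\in\KK^N$ such that
$\sum_l\lambda_l\partial_jy_l=0$ for all $j\ge0$ has a basis in $C^N$.
\end{lemma}

\begin{proof}
By the Leibniz rule and induction on $i$, this space is stable under
every $\partial_i$. If $\lambda$ belongs to its reduced echelon basis
and $i\ge1$, then $\partial_i\lambda$ vanishes at all pivots, hence
is zero.
\end{proof}

Let now $H=(H_\nu)$ be a sequence of positive numbers tending to
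infinity. The \emph{small} elements at the scale $H$ form the field
\[
k=k_H=\{y\in\KK\,;\ h(y)=o(H)\}.
\]
It contains $K$ and is algebraically closed in $\KK$. For
$y\in k^\times$ and any fixed place $v$ we have $\log|y|_v=o(H)$. By
the Riemann--Roch theorem, each element of $k$ is a quotient of two
$S$-integral elements of $k$, so $k$ is stable under the
$\partial_j$. We write $k[C]$ for the ring and $kC$ for the field
generated by $k$ and $C$. An element of $k[C]$ is a $k$-linear
combination of finitely many constants, so its derivatives span a
finite-dimensional space over $k$.

Put $\|y\|=\lim\ell(y)/H$. This quantity vanishes on $k$ and satisfies
\[
\|y+y'\|\le\max(\|y\|,\|y'\|),\qquad\|yy'\|\le\|y\|+\|y'\|,\qquad
\|\partial_jy\|\le\|y\|.
\]
Let $\mathcal O$ be the ring of those $y\in\KK$ with $\|y\|<\infty$
which become $S$-integral after multiplication by an element of
$k^\times$. It contains $k$, it is stable under the $\partial_j$, and
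\begin{equation}\label{heightnorm}
\lim h(y)/H\le|S|\,\|y\|\qquad(y\in\mathcal O).
\end{equation}
In particular an element of $\mathcal O$ is small if and only if
$\|y\|=0$.

\section{Nondegenerate sequences}

We state here the result from which those of the introduction will be
derived.

\subsection{Key theorem}
\begin{defi}
A sequence $(P_\nu)$ in $K^g$ is \emph{nondegenerate} if
$h(P_\nu)\to\infty$ and
\[
\liminf_{\nu\to\infty}h(e\cdot P_\nu)/h(P_\nu)>0
\quad\text{for all }e\in E^g\setminus\{0\}.
\]
A sequence is \emph{generic} if every nonzero polynomial over
$\overline K$ vanishes at only finitely many of its terms.
\end{defi}

\begin{theo}\label{key}
Let $(P_\nu)$ be a nondegenerate sequence in a finitely generated
submodule $\Gamma$ of $K^g$. Let $(Q_\nu)$ be a generic sequence in
$K^{g'}$, $g'\ge0$, with $h(Q_\nu)=o(h(P_\nu))$. Let $F$ and $G$ be
nonzero coprime polynomials over $K$ in $g+g'$ variables. Then $F$
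and $G$ do not vanish at $(P_\nu,Q_\nu)$ for large $\nu$, and
\[
\hg\bigl(F(P_\nu,Q_\nu),G(P_\nu,Q_\nu)\bigr)=o(h(P_\nu)).
\]
\end{theo}

\subsection{First reductions}\label{reductions}
The statement is insensitive to finite extensions of $K$. Conjugating
$\phi$ by a homothety, and rescaling the points and the polynomials
accordingly, changes heights by a bounded amount. We may therefore
use the normalisations of Section~\ref{prelim}. The hypotheses pass
to subsequences, so in arguing by contradiction we are free to
extract.

\subsection{Strategy}
We show in Section~\ref{prelude} that a nondegenerate sequence,
viewed as a point of $\KK^g$, satisfies no algebraic relation over
$kC$. High Frobenius powers are constants. This will imply that terms
of the sequence with very different heights, once raised to the same
height, are algebraically independent over $k$. The auxiliary
polynomials of Section~\ref{proof} can then be found by linear algebra
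over the field $k$, and their values are automatically nonzero.

\section{Prelude: algebraic independence}\label{prelude}

In this section $P\in\KK^g$ is the class of a nondegenerate sequence
in $\Gamma$. We put $n=(n(P_\nu))$ and work at the scale $H=d^n$. Thus
$P\in\mathcal O^g$, and $e\cdot P\notin k$ for every nonzero
$e\in E^g$.

\begin{prop}\label{independence}
The coordinates of $P$ are algebraically independent over $kC$.
\end{prop}

We shall turn a hypothetical relation into an additive one,
$\Theta(P)\in kC$, and then estimate in two incompatible ways the
dimension spanned by the derivatives of $\Theta(P)$ modulo $k$.

\subsection{Approximation by constants}
\begin{lemma}\label{approx}
For each integer $\kappa\ge1$ we can write $P=P'+U$, where each
coordinate of $P'$ is a $k$-linear combination of $\kappa$ constants,
$U\in\mathcal O^g$ and $\|U\|\le dBp^{-\kappa}$.
\end{lemma}

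\begin{proof}
Apply Lemma~\ref{descent} with $i=\lfloor n/2\rfloor$. The
difference $P-f^i(P^{[i]})$ and all the coefficients of $f^i$ are
$S$-integral of size at most $d^iB=o(H)$. Let $P'$ be the
contribution to $f^i(P^{[i]})$ of the monomials of degrees
$d^i,d^i/p,\dots,d^i/p^{\kappa-1}$. These degrees tend to infinity,
so $P'$ has the required form. The other monomials contribute a size
of at most $d^iB+d^ip^{-\kappa}\cdot d^{n-i+1}B$.
\end{proof}

\subsection{Reduction to an additive relation}
The number of terms in Lemma~\ref{approx} grows linearly with
$\kappa$, whereas the error decreases exponentially. This is what the
next proof exploits.

\begin{lemma}\label{additive}
If the coordinates of $P$ are algebraically dependent over $kC$, there
is a nonzero additive polynomial $\Theta\in k[X_1,\dots,X_g]$ with
$\Theta(P)\in kC$.
\end{lemma}

\begin{proof}
Let $\delta\ge1$ be the least degree of a relation. Let $I$ be the
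$kC$-space of relations of degree at most $\delta$, and let
$J\subset\KK[Z]$ be the $\KK$-span of the polynomials $\Phi(P+Z)$,
$\Phi\in I$. The passage to the homogeneous part of degree $\delta$
is injective on $I$, hence on $J$. So all nonzero elements of $J$ have
degree exactly $\delta$. They vanish at $Z=0$, and
$\dim_\KK J=\dim_{kC}I$.

We first show that the reduced echelon basis $(\Theta_b)$ of $J$ has
coefficients in $k$. Fix a basis of $I$ with coefficients in $k[C]$,
and write $P=P'+U$ as in Lemma~\ref{approx}. For $\Phi$ in this
basis, the polynomials $\Phi(P'+Z)$ are $C$-linear combinations of
polynomials $G_1,\dots,G_N\in k[Z]$ of degree at most $\delta$, with
$N=O(\kappa^\delta)$. Let $\Lambda\subset\KK^N$ be the space attached
by Lemma~\ref{wronskian} to the elements $G_l(U)$, and consider the
map
\[
\Lambda\to\KK[Z],\qquad\lambda\mapsto\sum_l\lambda_lG_l(U+Z).
\]
A vector $\lambda\in C^N$ lies in $\Lambda$ exactly when
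$\Phi=\sum_l\lambda_lG_l(X-P')$ lies in $I$, and its image is then
$\Phi(P+Z)$. Every element of our basis of $I$ arises in this way.
Since $\Lambda$ is spanned by constant vectors, its image is $J$.

By Cramer's rule, $\Lambda$ is also spanned by vectors whose nonzero
entries are, up to sign, minors of order at most $N$ of the matrix
$(\partial_j(G_l(U)))_{j,l}$. Hence $J$ is spanned by polynomials
whose coefficients $y$ lie in $\mathcal O$ and satisfy
$\|y\|\le(N+1)\delta\|U\|$. A coefficient $c$ of some $\Theta_b$ is a
quotient of two minors of order $\dim J$ formed with such elements.
By \eqref{heightnorm} we get $\lim h(c)/H=O(\kappa^\delta p^{-\kappa})$.
As $\kappa$ is arbitrary, $c\in k$.

Let $Z^{\mu_b}$ be the pivot monomial of $\Theta_b$; we have
$\mu_b\ne0$. For $\Phi\in I$ write
$\Phi(X+Z)=\sum_\mu\Phi_\mu(X)Z^\mu$. The equality
\[
\Phi(X+Z)-\Phi(X)=\sum_b\Phi_{\mu_b}(X)\Theta_b(Z)
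\]
holds for $X=P$. Its coefficients with respect to $Z$ are polynomials
in $X$ over $kC$ of degree less than $\delta$, so it holds
identically. For $\mu\ne0$ the coefficient of $X^\mu$ belongs to $J$,
by the right-hand side, and has degree less than $\delta$, by the
left-hand side. It is therefore zero. Thus $\Phi-\Phi(0)$ is additive
and lies in the $kC$-span of the $\Theta_b$. The map
$\Phi\mapsto\Phi-\Phi(0)$ is injective on $I$, so by dimension its
image is the whole of this span. Each $\Theta_b$ is consequently of
the form $\Phi-\Phi(0)$, and then $\Theta_b(P)=-\Phi(0)\in kC$.
\end{proof}

\subsection{A finiteness lemma}
\begin{lemma}\label{finite}
Let $\Theta$ be an additive polynomial over $k$ with
$\Theta(P)\in kC$. Then the $\partial_j(\Theta(P))$, $j\ge0$, span a
finite-dimensional $k$-subspace of $\mathcal O/k$.
\end{lemma}

\begin{proof}
Let $V\subset\mathcal O$ be the $k$-span of these derivatives. In the
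notation of Lemma~\ref{approx}, $\Theta(P)=\Theta(P')+\Theta(U)$. The
derivatives of $\Theta(P')\in k[C]$ span a finite-dimensional space,
and $\|\partial_j(\Theta(U))\|\le(\deg\Theta)dBp^{-\kappa}$ for all
$j$. So for every $\eta>0$ the subspace $\{y\in V\,;\ \|y\|\le\eta\}$
has finite codimension in $V$. It remains to see that $\|\cdot\|$
takes only finitely many values on $V$.

Fix $v\in S$ and put $w(y)=\lim H^{-1}\log|y|_v\in[-\infty,\infty]$.
Write $\Theta(P)=\alpha/\beta$ with $\alpha,\beta\in k[C]$. Let
$\mathcal A$ be the $k$-algebra generated by the
$\partial_j\beta/\beta$, and $\mathcal N$ the $\mathcal A$-module
generated by the $\partial_j\alpha/\beta$. Both are finitely
generated, and $V\subset\mathcal N$ by the Leibniz rule. By
\eqref{continuity}, $w\le0$ on $\mathcal A$ and $w\le\|\Theta(P)\|$ on
$\mathcal N$.

Consider the prime ideal $\mathfrak p=\{w<0\}$ of $\mathcal A$ and,
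for $\eta\ge0$, the submodules $\mathcal N_\eta=\{w\le\eta\}$ of
$\mathcal N$. As $\mathfrak p$ is finitely generated, we have
$\mathfrak p^i\mathcal N\subset\mathcal N_0$ for some $i$. As $w$
vanishes on $\mathcal A\setminus\mathfrak p$, each $\mathcal N_\eta$
is determined by its localisation at $\mathfrak p$. But
$(\mathcal N/\mathfrak p^i\mathcal N)_{\mathfrak p}$ has finite
length, so the chain $(\mathcal N_\eta)_{\eta\ge0}$ has finitely many
distinct members. Hence $w$ takes finitely many positive values on
$V$. This holds for each $v\in S$, which proves the lemma.
\end{proof}

\subsection{The action of $f$ on relations}
Let $\mathcal J$ be the $k$-space with basis the symbols
$(\partial_jX_l)^{p^i}$, for $i,j\ge0$ and $1\le l\le g$. The symbols
with $j=0$ span the space $\mathcal M=k\{\tau\}^g$ of additive
polynomials. The Leibniz rule defines
$\partial_j\Theta\in\mathcal J$ for $\Theta\in\mathcal M$. It also
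makes $\mathcal J$ a module over the polynomial ring $k[t]$, with
\[
(t\,\Xi)(X)=\Xi(f(X)),
\]
and $\mathcal M$ is a submodule. Put
$\mathcal R=\{\Xi\in\mathcal J\,;\ \Xi(P)\in k\}$.

\begin{lemma}\label{shift}
The space $\mathcal R$ is a $k[t]$-submodule of $\mathcal J$.
\end{lemma}

\begin{proof}
Let $\Xi\in\mathcal R$; we must show that $\|\Xi(f(P))\|=0$. Fix
$\kappa\ge1$, put $K'=K(u_1,\dots,u_\kappa)$, and let $u'$ and $u''$
be the truncations of $u$ and $u^{-1}$ after the term in
$\tau^{-\kappa}$. They act on $\overline K$. The operator $u'u''-1$
involves only powers $\tau^i$ with $i<-\kappa$, and by \eqref{conj}
the operator $fu'-u'\tau^R$ involves only powers with $i<R-\kappa$.
Let $y\in K^g$ and $x=u''(y)$. Induction on $N$, using
\eqref{growth}, gives
\[
\ell\bigl(f^N(y)-u'(x^{d^N})\bigr)\le
d^N\bigl(p^{-\kappa}\ell(y)+c_\kappa\bigr)\qquad(N\ge0),
\]
where $c_\kappa\ge B$ depends neither on $y$ nor on $N$.

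Take a fixed integer $j$ so large that $c_\kappa d^{-j}\le p^{-\kappa}$.
The point $y=P^{[n-j]}$ ranges over a finite set, so it is independent
of $\nu$ on a set of the ultrafilter. With $D=d^{n-j}$, the preceding
inequality and Lemma~\ref{descent} yield
\begin{equation}\label{twoapprox}
\|P-u'(x^D)\|=O(p^{-\kappa}),\qquad
\|f(P)-u'(x^{dD})\|=O(p^{-\kappa}),
\end{equation}
with constants independent of $\kappa$. The coordinates of $x$ are
purely inseparable over $K'$, so for each fixed $i$ those of
$x^{D/p^i}$ are constants in the ultrapower of $K'$. Consequently
\[
\Xi(u'(x^D))=\sum_ic_ix_i^D,\qquad
\Xi(u'(x^{dD}))=\sum_ic_ix_i^{dD},
\]
with the same finitely many $c_i\in kK'$ and the same fixed elements
$x_i\in\overline K$ in both sums. By \eqref{constants}, the $D$-th
and $dD$-th power maps fix the constant field of $K'$. We may
therefore regroup the two sums simultaneously so that the $c_i$ are
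linearly independent over this field, and hence over
$\overline{\FF}_p$.

Consider a place $v$ above $S$ of the field generated over $K'$ by
the $x_i$, and expand $x_i=\sum_l\zeta_{il}\pi^l$ in a uniformiser,
with coefficients in the finite residue field. If the $x_i$ are not
all zero, let $l$ be least such that some $\zeta_{il}$ is nonzero.
Then $\sum_ic_i\zeta_{il}^D$ is nonzero and has height $o(H)$. Since
$D=d^{-j}H$, it follows that
\[
\log\Bigl|\sum_ic_ix_i^D\Bigr|_v=D\max_i\log|x_i|_v+o(H).
\]
The same holds with $dD$ in place of $D$. Thus
$\|\Xi(u'(x^{dD}))\|=d\,\|\Xi(u'(x^D))\|$. Now $\Xi$ is additive and
multiplies $\|\cdot\|$ by at most a fixed power of $p$. From
\eqref{twoapprox} and $\|\Xi(P)\|=0$ we obtain
$\|\Xi(f(P))\|=O(p^{-\kappa})$, and $\kappa$ is arbitrary.
\end{proof}

\begin{lemma}\label{norelation}
We have $\mathcal R\cap\mathcal M=0$.
\end{lemma}

\begin{proof}
Otherwise choose a minimal set of variables, say $X_1,\dots,X_b$,
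supporting a nonzero element of $\mathcal R\cap\mathcal M$. The
elements so supported form a left $k\{\tau\}$-module, which by
minimality projects injectively to a left ideal of $k\{\tau\}$. It is
thus generated by one element $(\Theta_1,\dots,\Theta_b)$, with all
$\Theta_l\ne0$. By Lemma~\ref{shift} there is $\lambda\in k\{\tau\}$
with $\Theta_lf=\lambda\Theta_l$ for all $l$.

Over $\overline k$ write $\Theta_l=\tau^{i_l}\Theta_l'$ with
$\Theta_l'$ separable. The linear coefficient of $\lambda$ is
$\theta^{p^{i_l}}$, so the $i_l$ are all equal, and
$\Theta_l'f=\lambda'\Theta_l'$ for some
$\lambda'\in\overline k\{\tau\}$ independent of $l$. The kernel of
$\Theta_1'$ is finite and stable under $f$, so some nonzero element
of $\FF_p[f]$ factors as $\Psi\Theta_1'$. As it commutes with $f$, we
get $\Psi\lambda'=f\Psi$. The nonzero polynomials
$e_l=\Psi\Theta_l'$ then commute with $f$, and they belong to $E$ by
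Lemma~\ref{commutant}. Finally $\sum_le_l(P_l)$ lies in
$\overline k\cap\KK=k$, against the nondegeneracy of $P$.
\end{proof}

\subsection{Poles}
The next lemma depends on the transcendence of $\theta$ over $\FF_p$
but not on the point $P$.

\begin{lemma}\label{poles}
The $k[t]$-module $\mathcal J/\mathcal M$ is torsion. If
$\Theta\in\mathcal M$ is nonzero, the images of the
$\partial_j\Theta$ in $\mathcal J\otimes_{k[t]}k(t)$ span an
infinite-dimensional space over $k$.
\end{lemma}

\begin{proof}
The module $\mathcal J$ is a direct sum over the $g$ variables, so we
may suppose $g=1$. Put $X_{i,j}=(\partial_jX)^{p^i}$ and
$\xi_i=\sum_jX_{i,j}s^{jp^i}$. The action of $t$ is given by
\begin{equation}\label{action}
\bigl(t-(\Delta\theta)^{p^i}\bigr)\xi_i
=\sum_{l=1}^R(\Delta a_l)^{p^i}\xi_{i+l}.
\end{equation}
For $j\ge1$ this expresses $(t-\theta^{p^i})X_{i,j}$ as a $k$-linear
combination of the $X_{i',j'}$ with $i'\ge i$ and $j'<j$. The first
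assertion follows by induction on $j$.

Write $\Theta=\sum_{i'\ge i}b_{i'}X^{p^{i'}}$ with $b_i\ne0$, and let
$\mathcal B$ be the local ring of $k[t]$ at $t=\theta^{p^i}$. By
consideration of degrees, the $X_{i',0}$ with $i'>i$ span a free
$k[t]$-module with basis $X_{i+1,0},\dots,X_{i+R,0}$, of finite
codimension in $\mathcal M$. These $R$ elements form a basis of
$\mathcal J\otimes k(t)$; let $\chi$ be the last coordinate in this
basis. For $i'>i$ the element $t-\theta^{p^{i'}}$ is a unit of
$\mathcal B$, so the same induction on $j$ shows that
$\chi(\xi_{i'})\in\mathcal B[[s]]$. The image under $\chi$ of the
right-hand side of \eqref{action} is thus an element $\omega$ of
$\mathcal B[[s]]$, and its constant term is $a_R^{p^i}=1$. We obtain
\[
\sum_j\chi(\partial_j\Theta)s^j
=\sum_{i'\ge i}(\Delta b_{i'})\chi(\xi_{i'})
\equiv\frac{(\Delta b_i)\,\omega}{t-(\Delta\theta)^{p^i}}
\pmod{\mathcal B[[s]]},
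\]
where the numerator is a unit of $\mathcal B[[s]]$.

If the $\chi(\partial_j\Theta)$ spanned a finite-dimensional space,
the orders of their poles at $\theta^{p^i}$ would be bounded. Then
$t-(\Delta\theta)^{p^i}$ would divide a power of $t-\theta^{p^i}$ in
$\mathcal B[[s]]$. Substituting $(\Delta\theta)^{p^i}\in k[[s]]$ for
$t$ would give $\Delta\theta=\theta$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{independence}]
By Lemmas~\ref{shift} and~\ref{norelation}, the $k[t]$-module
$\mathcal R$ embeds in $\mathcal J/\mathcal M$, so it is torsion. The
map $\mathcal J\to\mathcal J\otimes k(t)$ therefore factors through
$\mathcal J/\mathcal R$, which evaluation at $P$ embeds in
$\mathcal O/k$. By Lemma~\ref{poles}, for every nonzero
$\Theta\in\mathcal M$ the derivatives of $\Theta(P)$ span an
infinite-dimensional subspace of $\mathcal O/k$. Lemma~\ref{finite}
shows that $\Theta(P)\notin kC$, and Lemma~\ref{additive} concludes.
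\end{proof}

\section{Proof of the key theorem}\label{proof}

The class $Q$ of $(Q_\nu)$ has coordinates which are small and
algebraically independent over $K$. By
Proposition~\ref{independence}, the coordinates of $(P,Q)$ are
algebraically independent over $K$. This applies to every
subsequence, so $F$ and $G$ vanish at only finitely many of the
points $(P_\nu,Q_\nu)$.

Suppose that the estimate of Theorem~\ref{key} fails. After
extraction, there is $\gamma>0$ for which one of the following holds
for all $\nu$:
\begin{align}
&\sum_{v\notin S}\log^+\frac1{\max(|F(P_\nu,Q_\nu)|_v,
|G(P_\nu,Q_\nu)|_v)}\ge\gamma d^{n(P_\nu)},\label{caseone}\\
&\log|F(P_\nu,Q_\nu)|_{v_0}\le-\gamma d^{n(P_\nu)}
\quad\text{for a fixed }v_0\in S.\label{casetwo}
\end{align}

\subsection{Choice of the points}
Let $m$ be a large integer. It will be chosen in terms of $\gamma$,
$g$, $d$, $B$, $S$ and the degrees of $F$ and $G$ only. Let $j$ be an
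integer with $d^j\ge m$. Extracting again, we arrange that
$n(P_{\nu+1})-n(P_\nu)\to\infty$ and that $P_\nu^{[n(P_\nu)-j]}$ is
independent of $\nu$.

For $0\le i\le m$ let $P^{(i)}$, $Q^{(i)}$ and $n_i$ be the classes of
the shifted sequences $(P_{\nu+i})$, $(Q_{\nu+i})$ and
$(n(P_{\nu+i}))$. Let $k_i$ be the field of small elements at the
scale $d^{n_i}$. The notation $k$, $\mathcal O$, $\|\cdot\|$ will now
refer to the scale $H=d^{n_m}$. Put
\[
D_i=d^{n_m-n_i},\qquad Y_i=(P^{(i)})^{D_i},
\]
powers of vectors being taken coordinatewise. The $D_i$-th power map
is a field embedding of $k_i$ in $k$.

\begin{lemma}\label{twists}
The coordinates of $Y_0,\dots,Y_m$ are algebraically independent
over~$k$.
\end{lemma}

\begin{proof}
Let $i$ be least such that $Y_0,\dots,Y_i$ satisfy a nontrivial
relation. We may take its coefficients $S$-integral. All monomials in
the relation are $D_i$-th powers. Decompose the coefficients by
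Lemma~\ref{components} with $D=D_i$, select for each $\nu$ an index
$l$ whose components are not all zero, and take $D_i$-th roots. We
obtain a nonzero polynomial over $k_i$ which vanishes at
\[
\bigl((P^{(0)})^{D_0/D_i},\dots,(P^{(i-1)})^{D_{i-1}/D_i},
P^{(i)}\bigr).
\]
The first $i$ arguments have coordinates in $C$. By
Proposition~\ref{independence} applied to $P^{(i)}$, every
coefficient with respect to the last group of variables vanishes at
these arguments. Raising to the power $D_i$ gives a nontrivial
relation over $k$ between $Y_0,\dots,Y_{i-1}$. This contradicts the
choice of $i$ and, if $i=0$, is absurd.
\end{proof}

We next express that the $Y_i$ are almost proportional. Put
$W=(P^{(0)})^{D_0/d^j}$.

\begin{lemma}\label{collinear}
For $1\le i\le m$ there is an additive polynomial $\psi_i$ of degree
$d^j$ over $k$ such that $U_i=Y_i-\psi_i(W)$ is $S$-integral and
\[
\max(\|W\|,\|U_i\|)\le d^{1-j}B.
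\]
\end{lemma}

\begin{proof}
The bound for $W$ follows from $\ell(P^{(0)})\le d^{n_0+1}B$. By our
second extraction and Lemma~\ref{descent}, there is $y\in\Gamma$ with
$\ell(P^{(i)}-f^{n_i-j}(y))\le d^{n_i-j}B$ for all $i$. With
\eqref{growth} this gives
$\ell(P^{(i)}-f^{n_i-n_0}(P^{(0)}))\le d^{n_i-j}B$, so that
\[
\bigl\|Y_i-f^{n_i-n_0}(P^{(0)})^{D_i}\bigr\|\le d^{-j}B.
\]
The additive polynomial $f^{n_i-n_0}(X)^{D_i}$ has degree $D_0$ and
$S$-integral coefficients of size at most $D_0B=o(H)$. We write the
sum of its terms of degree at least $D_0/d^j$ as
$\psi_i(X^{D_0/d^j})$. The value at $P^{(0)}$ of the remaining terms
has size at most $\ell(W)+D_0B$.
\end{proof}

Finally, let $F_i,G_i\in k[X_1,\dots,X_g]$ be obtained from
$F(X,Q^{(i)})$ and $G(X,Q^{(i)})$ by raising the coefficients to the
power $D_i$. They are coprime, by Gauss's lemma and the algebraic
independence of $Q^{(i)}$ over $K$. Their degrees $a$ and $b$ are
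those of $F$ and $G$ in the first $g$ variables, and
\begin{equation}\label{values}
F_i(Y_i)=F(P^{(i)},Q^{(i)})^{D_i},\qquad
G_i(Y_i)=G(P^{(i)},Q^{(i)})^{D_i}.
\end{equation}

\subsection{The space of auxiliary polynomials}
Let $\mathsf W,\mathsf U_1,\dots,\mathsf U_m$ be groups of $g$
indeterminates and put $\mathsf Y_i=\mathsf U_i+\psi_i(\mathsf W)$.
Write $N(L)=\binom{L+g}g$, and note that $N(cL)\le c^gN(L)$ for every
integer $c\ge1$. For $L\ge1$ let $V_L$ be the space of polynomials
over $k$ of degree at most $d^jL$ in $\mathsf W$ and at most $L$ in
each $\mathsf U_i$. Its dimension is $N(d^jL)N(L)^m$.

Let $\Phi\in V_L$ be nonzero. Since $W^{d^j}=Y_0$,
Lemma~\ref{twists} shows that $\Phi(W,U)$ is a nonzero element of
$\mathcal O$. Lemma~\ref{collinear} gives
\begin{equation}\label{size}
\|\Phi(W,U)\|\le(d^j+m)L\,d^{1-j}B\le2dBL.
\end{equation}
The point is that this bound does not depend on $m$.

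\subsection{Estimates of ranks}
\begin{lemma}\label{rankone}
Let $\delta=\max(a,b,1)$ and $L=2^gg\delta\lceil\sqrt m\rceil$. Some
nonzero $\Phi\in V_L$ lies in the product of the ideals
$(F_i(\mathsf Y_i),G_i(\mathsf Y_i))$, $1\le i\le m$.
\end{lemma}

\begin{proof}
The elements $\mathsf W,\mathsf Y_1,\dots,\mathsf Y_m$ form a system
of coordinates in which these ideals involve disjoint groups of
variables. Their product is therefore their intersection.

Among the polynomials in $g$ variables of degree at most $L$, consider
the sum of the space of multiples of $F_i$ and the space of multiples
of $G_i$. By coprimality its codimension is
\[
N(L)-N(L-a)-N(L-b)+N(L-a-b)\le\frac{ab\,g^2}{L^2}N(L).
\]
For one index $i$, substitute $\mathsf Y_i-\psi_i(\mathsf W)$ for
$\mathsf U_i$ in an element of $V_L$. The result has degree at most
$L$ in $\mathsf Y_i$ and in each other $\mathsf U_{i'}$, and at most
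$2d^jL$ in $\mathsf W$. Membership of the $i$-th ideal is thus
ensured by at most $2^gg^2\delta^2L^{-2}\dim V_L$ linear conditions.
By the choice of $L$, the total over all $i$ is less than $\dim V_L$.
\end{proof}

\begin{lemma}\label{ranktwo}
Suppose $a\ge1$ and let $M\ge1$ be an integer. If $m$ is large enough
in terms of $M$, $a$ and $g$, some nonzero $\Phi\in V_a$ lies in
$(F_1(\mathsf Y_1),\dots,F_m(\mathsf Y_m))^M$.
\end{lemma}

\begin{proof}
In the coordinates $\mathsf W,\mathsf Y_1,\dots,\mathsf Y_m$, an
element of $V_a$ has degree at most $a$ in each $\mathsf Y_i$ and at
most $(m+1)d^ja$ in $\mathsf W$. For each $i$ choose a basis,
containing $F_i$, of the polynomials of degree at most $a$ in
$\mathsf Y_i$. In the product basis, at most $Mm^M(N(a)-1)^m$ elements
have fewer than $M$ factors $F_i$. It suffices to cancel their
coefficients, which imposes at most
\[
(m+1)^gMm^M\bigl(1-1/N(a)\bigr)^m\dim V_a
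\]
linear conditions. This is less than $\dim V_a$ for large $m$.
\end{proof}

\subsection{Conclusion}
\subsubsection{Places outside $S$}
Assume \eqref{caseone} and take $L$ and $\Phi$ as in
Lemma~\ref{rankone}. Then $\Phi$ is a combination, with coefficients
in $k[\mathsf W,\mathsf Y]$, of products of $m$ factors, the $i$-th
being $F_i(\mathsf Y_i)$ or $G_i(\mathsf Y_i)$. Only finitely many
elements of $k$ occur in this expression, and $W$ and the $Y_i$ are
$S$-integral. The ultrametric inequality, \eqref{values} and
\eqref{caseone} give
\[
\sum_{v\notin S}\log|\Phi(W,U)|_v\le
-\sum_{i=1}^mD_i\,\gamma d^{n_i}+o(H)=-m\gamma H+o(H).
\]
By the product formula and \eqref{size}, we find
\[
m\gamma\le2dB|S|L=2^{g+1}g\delta\,dB|S|\lceil\sqrt m\rceil,
\]
which is false for large $m$.

\subsubsection{A place of $S$}
Assume \eqref{casetwo}, so that $\log|F_i(Y_i)|_{v_0}\le-\gamma H$ for
all $i$. Then $F_i\notin k$, so $a\ge1$. Choose $x\in K^g$ at which
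the homogeneous part of degree $a$ of $F_i$ does not vanish. The
polynomial $\lambda\mapsto F_i(Y_i+\lambda x)$ has degree $a$ and
leading coefficient in $k^\times$. Its smallest root provides, for
each $\nu$ in a set of the ultrafilter, a zero $Y_i^*$ of $F_i$ over
$\overline{K_{v_0}}$ with
\[
\log|Y_i^*-Y_i|_{v_0}\le-\gamma H/a+o(H).
\]
Fix an integer $M>2a^2dB(|S|+1)/\gamma$ and take $m$ and $\Phi$ as in
Lemma~\ref{ranktwo}. The polynomial $\Phi(W,\mathsf U)$ vanishes to
order at least $M$ at the point $U^*$ with components
$U_i^*=U_i+Y_i^*-Y_i$. Its Hasse derivatives at $U^*$ are values of
elements of $V_a$, and at $v_0$ they obey the same bound as in
\eqref{size}. Taylor's formula gives
\[
\log|\Phi(W,U)|_{v_0}\le(2dBa-M\gamma/a)H+o(H).
\]
On the other hand, by \eqref{heightnorm} and \eqref{size},
\[
\log|\Phi(W,U)|_{v_0}\ge-h(\Phi(W,U))\ge-2dBa|S|H+o(H).
\]
This contradicts the choice of $M$. Theorem~\ref{key} is proved.

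\subsection{Proofs of the statements of the introduction}
\subsubsection{Theorem~\ref{main}}
We argue by induction on $g$, for all fields $K$ at once. The special
hypersurfaces form a countable set. If the theorem fails, there is
therefore a sequence $(P_\nu)$ in $\Gamma$, each term of which
violates the conclusion, such that every special hypersurface contains
only finitely many terms. In particular $h(P_\nu)\to\infty$. By a
diagonal extraction we may suppose that $h(e\cdot P_\nu)/h(P_\nu)$
converges for every $e\in E^g$.

For nonzero $e_0\in E$ we have $h(e_0(y))=(\deg e_0)h(y)+O(1)$. Hence
the $e$ for which the limit is zero form a saturated $E$-submodule
$\mathfrak n$ of $E^g$, of rank $g'<g$. Choose a matrix
$\pi\in\mathrm M_g(E)$ with nonzero determinant whose last $g'$ rows
lie in $\mathfrak n$. Its other rows are then independent modulo
$\mathfrak n$. The adjugate matrix $\hat\pi$ defines a finite
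surjective endomorphism of $\mathbf G_a^g$. The $A$-module
$\hat\pi^{-1}(\Gamma)$ is finitely generated, so it lies in $K^g$
after a finite extension of $K$. Write
\[
P_\nu=\hat\pi(P_\nu',Q_\nu),\qquad
P_\nu'\in K^{g-g'},\quad Q_\nu\in K^{g'}.
\]
Then $(\det\pi)(P_\nu',Q_\nu)=\pi(P_\nu)$. It follows that
$h(Q_\nu)=o(h(P_\nu))$, that $h(P_\nu')$ has the same order as
$h(P_\nu)$, and that $(P_\nu')$ is nondegenerate.

A relation $e\cdot Q_\nu=c$ with $e\ne0$ places $P_\nu$ on a fixed
special hypersurface, so it holds for finitely many $\nu$ only. If
$g'>0$, the induction hypothesis with $G=1$ shows that $(Q_\nu)$ is
generic. Since $\hat\pi$ is finite, $F\circ\hat\pi$ and
$G\circ\hat\pi$ are nonzero and coprime. Theorem~\ref{key} now shows
that $P_\nu$ satisfies the conclusion of Theorem~\ref{main} for large
$\nu$, a contradiction.

\subsubsection{Theorem~\ref{bcz} and Corollary~\ref{order}}
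Apply Theorem~\ref{main} with $F=X_1$, $G=X_2$ and $\Gamma$ generated
by $(x,y)$. For $e\ne0$ the point $e_1(x)+e_2(y)$ is not torsion, by
independence. A special hypersurface therefore contains
$(\phi_a(x),\phi_a(y))$ for at most one $a$. Theorem~\ref{bcz}
follows, because $\deg\gcd\le\hg$ and
$h(\phi_a(x),\phi_a(y))=O(q^{r\deg a})$.

For the corollary, $a_N\ne0$ since $A/NA$ is finite, and $N$ divides
the nonzero polynomials $\phi_{a_N}(x)$ and $\phi_{a_N}(y)$. Thus
$\deg a_N$ tends to infinity with $\deg N$, and Theorem~\ref{bcz}
gives $\deg N=o(q^{r\deg a_N})$.

\end{document}
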